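\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\fl}{\mathfrak l}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\Cross}{\mathrm{Cross}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tE}{\widetilde E}

\title{Sharp asymptotics of the disconnection time of thin cylinders\\ and a phase transition for planar random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

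\begin{document}
\maketitle

\begin{abstract}
We find the limit law of the time at which simple random walk disconnects the cylinder $(\Z/N\Z)\times(\Z/w\Z)^{d-1}\times\Z$, $d\ge2$, for a range of widths $w$ that includes all powers of $\log N$. These graphs converge locally to $\Z^{d+1}$, yet the critical level $u_*$ of random interlacements has to be replaced by $u_*+\frac{d+1}{2\pi}w^{1-d}\log N$. The shift comes from a phase transition of planar random walk. After $aN^2\log N$ steps on the two-dimensional torus, the sites visited more than a fixed number of times form only small clusters if $a<1/\pi$. If $a>1/\pi$, the local time percolates up to height $(a-1/\pi+o(1))\log N$. The main tool is an observable that stays almost harmonic when one conditions on local times.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Simple random walk on a discrete cylinder eventually separates its two ends. Dembo and Sznitman \cite{DS06} were the first to ask how long this takes. Sznitman showed in \cite{Szn08} that, for many bases, the answer is roughly the square of the volume of the base. In \cite{Szn09} he linked it to the critical level $u_*$ of the vacant set of random interlacements on $\Z^{d+1}$. Building on the sharpness theorem of \cite{DGRST}, Li, Liu and Wang \cite{LLW} proved that for the base $(\Z/N\Z)^d$, $d\ge2$, the disconnection time divided by $N^{2d}$ converges in law to
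\begin{equation}\label{eq:LLW}
\frac{u_*^2}{d+1}\,\zeta .
\end{equation}
Here $\zeta$ is the first time at which the maximal local time of a standard Brownian motion equals $1$.

The meaning of \eqref{eq:LLW} is that the cylinder breaks as soon as the mean number of visits per site reaches $u_*$ at some height. Interlacements describe the local picture for other bases as well \cite{Win10}, so one might expect the threshold to depend only on the local limit of the cylinder. In this paper we show that it does not, and we compute the correction. It is caused by a phase transition of planar random walk whose critical point is explicit.

\subsection{Main results}

Fix $d\ge2$ and integers $w=w_N$. Consider the base and the cylinder
\[
\mathbb T_N=(\Z/N\Z)\times(\Z/w\Z)^{d-1},\qquad \mathbb T_N\times\Z .
\]
Let $T_N$ be the first time at which the range of discrete-time simple random walk, started at the origin, disconnects the two ends of the cylinder.

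\begin{theorem}\label{thm:cyl}
Assume that $(\log\log N)^4\le w\le\exp((\log N)^{1/5})$, and set
\begin{equation}\label{eq:uN}
u_N=u_*+\frac{d+1}{2\pi}\cdot\frac{\log N}{w^{d-1}} .
\end{equation}
Then, as $N\to\infty$,
\[
\frac{T_N}{u_N^2\,|\mathbb T_N|^2}\Longrightarrow\frac{\zeta}{d+1}.
\]
\end{theorem}

In this range, $T_N/|\mathbb T_N|^2$ has the limit \eqref{eq:LLW} if and only if $w^{d-1}/\log N\to\infty$. At the other extreme, $w^{d-1}=o(\log N)$, both $u_*$ and $w$ disappear from the answer:
\[
\frac{T_N}{(N\log N)^2}\Longrightarrow\frac{d+1}{4\pi^2}\,\zeta .
\]

We now turn to the planar statement. Run simple random walk on $(\Z/N\Z)^2$ for $\lfloor aN^2\log N\rfloor$ steps, and let $\ell(x)$ be the number of visits to $x$. Let $\mathsf H_N$ be the largest value of $\min_{x\in\gamma}\ell(x)$ over non-contractible cycles $\gamma$.

\begin{theorem}\label{thm:torus}
There is an absolute constant $h_0$ such that, for fixed $a,b>0$, the following statements hold with probability tending to $1$.
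\begin{enumerate}
\item[(i)] If $a<1/\pi$, every component of $\{\ell>h_0\}$ has diameter $o(N)$.
\item[(ii)] If $b>a-1/\pi$, every component of $\{\ell>b\log N\}$ has diameter $o(N)$.
\item[(iii)] If $b<a-1/\pi$, every $*$-component of $\{\ell<b\log N\}$ has diameter $o(N)$.
\end{enumerate}
In particular $\mathsf H_N/\log N\to(a-1/\pi)_+$ in probability, and $\mathsf H_N$ is tight when $a<1/\pi$.
\end{theorem}

So the range of the walk, although connected at all times, has no robust macroscopic connection before time $\frac1\pi N^2\log N$. Just after that time it has connections on which every site is visited of the order of $\log N$ times.

The closest earlier work that we know is by Gao, Nolin and Qian \cite{GNQ}. They proved the existence of low crossings for occupation fields of planar loop soups and deduced connectivity properties of thick points of the walk. Aru, Garban and Sep\'ulveda \cite{AGS} showed that the set where a planar free field with several components has bounded norm does not percolate. We regard this as an effect of the same origin with the opposite sign. Thin tori of width $\log N$ are also the crossover case for cover and mixing times \cite{DDMP}. To our knowledge, neither the shift \eqref{eq:uN} nor the threshold $1/\pi$ has appeared before.

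\subsection{Sketch of proofs}

The constant can be guessed from the isomorphism theorem \cite{EKMRS}. If the local time $\ell$ has mean $u$ and $\varphi$ is an independent free field, then $\ell+\frac12\varphi^2$ has the law of $\frac12(\varphi+\sqrt{2u})^2$. The latter field percolates up to height about $u$. If removing $\frac12\varphi^2$ lowered this height by its mean $\frac1\pi\log N$, we would get Theorem \ref{thm:torus}. This is only a guess, since $\frac12\varphi^2$ fluctuates as much as its mean and the crossing depends on the field. Our proof does not use the isomorphism.

For the free field, one can rule out a crossing by exploring a level set and using that the conditional mean is harmonic off the explored set; see \cite{BLM,SS,Lup,DL}. We follow this plan. Local times are not a Markov field, so the harmonic function has to be replaced. Let $L$ be the conditional mean of $\ell(y)$ given the excursion endpoints of a box around $y$, and let $\Gamma$ be the part of the Green function at $y$ that comes from outside the box. We build an observable that behaves like $\sqrt{L+\Gamma/2}$ and whose conditional mean does not depend on the box.

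Proposition \ref{prop:harm} says that this observable is almost harmonic under any conditioning on local times outside the box. Its proof uses two operations that preserve those local times. One reconnects two excursions, in the spirit of the resampling property of loop soups \cite{Wer}. The other reverses the loops removed by loop erasure.

We then run an independent walk towards the explored set and apply optional stopping. Along a crossing, $L+\Gamma/2$ must be close to $u$ on average. Rare local irregularities do no harm, because sparse sets carry little harmonic measure. This gives one renormalization step over about $u^{3/5}$ dyadic scales, which we iterate. Below scale $w$ the cylinder is $(d+1)$-dimensional, and there we use interlacements and the good boxes of \cite{Szn17,LLW}.

\subsection{Organization of the article}

Section \ref{sec:prelim} contains notation and preliminaries. Section \ref{sec:red} states the planar result for Poisson excursions and reduces it to one renormalization step. Section \ref{sec:harm} constructs the observable, and Section \ref{sec:step} proves the step. Section \ref{sec:walk} passes to random walk, and Section \ref{sec:end} concludes.

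The constants $c,C>0$ may change from line to line. In Sections \ref{sec:red}--\ref{sec:step} they are absolute. Elsewhere they may depend on the dimension and on the fixed accuracy parameters.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}

We use the $\ell^\infty$-distance, write $B(x,r)$ for closed balls and $\partial A$ for the outer vertex boundary. Paths are nearest-neighbour, while $*$-paths may also make diagonal steps. The \emph{slab} is $\Z^2\times(\Z/w\Z)^{d-1}$. We write $\Delta\phi(y)$ for the average of $\phi$ over the neighbours of $y$, minus $\phi(y)$. For a finite set $D$, let $G_D$ be the Green function of the walk killed outside $D$, and $P_D(y,\cdot)$ its exit law. We use three standard facts \cite{LL}.

\begin{enumerate}
\item[(P1)] A positive harmonic function $\phi$ on $B(x,2\rho)\subset\Z^m$ is comparable to $\phi(x)$ on $B(x,3\rho/2)$. There its differences of order $j\le3$ are $O(\rho^{-j}\phi(x))$. By lifting to $\Z^{d+1}$, this also applies in the slab.
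\item[(P2)] In $\Z^2$, $G_{B(x,\rho)}(y,y')=\frac2\pi\log\frac{\rho}{1+|y-y'|}+O(1)$ for $y,y'\in B(x,3\rho/4)$.
\item[(P3)] A planar walk crosses an annulus with ratio of radii $\vartheta$ without making a circuit in it with probability at most $C\vartheta^{-c}$. A circuit meets every connected set that traverses the annulus.
\end{enumerate}

\subsection{Excursions and bridges}

The weight of a path $\gamma$ is $\wt(\gamma)=(\text{degree})^{-|\gamma|}$. A \emph{$D$-excursion} is an oriented path with both endpoints in $\partial D$ whose other vertices, at least one in number, lie in $D$. Let $\mu_D(a,b)$ be the total weight of the $D$-excursions from $a$ to $b$. Their normalized law is called a \emph{bridge}. The mean number of visits of a bridge to $y\in D$ is
\begin{equation}\label{eq:lambda}
\lambda^D_{a,b}(y)=\frac{P_D(y,a)P_D(y,b)}{\mu_D(a,b)} .
\end{equation}
If $D=B(x,2\rho)\subset\Z^2$ and $y\in B(x,\rho)$, then $\lambda^D_{a,b}(y)\le C$. Indeed, by (P1) it is comparable to its average over $B(x,\rho)$, and a bridge that has entered this ball spends a mean time $O(\rho^2)$ in it.

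Let $\PP^D_u$ be the law of the Poisson process of $D$-excursions with intensity $u\cdot\wt$. We call its points \emph{trajectories} and write $\ell(y)$ for their total number of visits to $y$. Let $B\cup\partial B\subset D$. We index by $i$ the $B$-excursions contained in the trajectories, write $a_i,b_i$ for their initial and final points, and set
\[
\lambda_i(y)=\lambda^B_{a_i,b_i}(y),\qquad L^B(y)=\sum_i\lambda_i(y).
\]
Let $\F_B$ be generated by the trajectories with the interiors of these excursions erased. Given $\F_B$, the $B$-excursions are independent bridges.

\begin{lemma}\label{lem:prod}
Let $y\in B$, $B\cup\partial B\subset B'$, $\Gamma=G_{B'}(y,y)-G_B(y,y)$ and $|s|\Gamma<1$. For a bridge in $B'$ from $a$ to $b$, the product over its $B$-excursions satisfies
\[
E\prod_i(1-s\lambda_i(y))=1-\frac{s}{1+s\Gamma}\lambda^{B'}_{a,b}(y).
\]
Under $\PP^{B'}_u$, the product over all $B$-excursions has mean $\exp(-us/(1+s\Gamma))$.
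\end{lemma}

\begin{proof}
The mean of $\sum_{i_1<\dots<i_k}\lambda_{i_1}\cdots\lambda_{i_k}$ is the mean number of increasing $k$-tuples of visits to $y$ that are separated by exits from $B$. Paths in $B'$ from $y$ to $y$ that leave $B$ have total weight $\Gamma$. Hence this mean is $\lambda^{B'}_{a,b}(y)\Gamma^{k-1}$, and we sum over $k$. The last claim follows from the Poisson exponential formula, since $\sum_{a,b}\mu_{B'}(a,b)\lambda^{B'}_{a,b}(y)=1$.
\end{proof}

When the $\lambda_i(y)$ are bounded by $C$, Chernoff's bound gives
\begin{equation}\label{eq:tail}
\PP^{B'}_u\big[|L^B(y)-u|\ge t\big]\le2\exp\Big(-\frac{ct^2}{(1+\Gamma)(u+t)}\Big).
\end{equation}
For $B=\{y\}$ this is a bound on $\ell(y)$.

\subsection{Cores and soft local times}

Let $I\subset D$. For $z\in I$, let $e_I(z)$ be the probability that the walk from $z$ leaves $D$ before returning to $I$, and put $\capa=\sum_ze_I(z)$. The \emph{core} of a $D$-excursion that meets $I$ is its part between the first and last visits to $I$. Under $\PP^D_u$ the cores form a Poisson process with intensity $u\nu$, where
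\[
\nu(\gamma)=e_I(z)\,\wt(\gamma)\,e_I(z')\qquad\text{for $\gamma$ from $z$ to $z'$}.
\]
The measure $\nu$ has mass $\capa$, and the $\nu$-integral of the number of visits to a site of $I$ is $1$. We write $\bar\nu=\nu/\capa$.

\begin{lemma}\label{lem:core}
Let $I\subset D$ be concentric boxes in $\Z^m$, with centre $x$ and radii $k\le k'/4$. In the slab, take instead products of planar boxes with the fibre, with $k\ge w$. A bridge from $a$ to $b$ has core $\gamma$ with probability
\[
\lambda^D_{a,b}(x)\,\nu(\gamma)\big(1+O(\sqrt{k/k'})\big).
\]
Consequently each successive core of a walk started outside $D$ has, given the past, density $1+O(\sqrt{k/k'})$ with respect to $\bar\nu$.
\end{lemma}

\begin{proof}
Let $y$ lie on the boundary of the concentric box of radius $2k$, and let $p_y\ge c/\log(k'/k)$ be the probability of leaving $D$ before hitting $I$. Subtract from $P_D(y,b)$ the contribution of paths that hit $I$. By (P1), the walk from $y$ leaves $D$ at $b$ before hitting $I$ with probability $P_D(x,b)(p_y+O(k/k'))$. Hence the walk from $z\in I$ does so, without returning to $I$, with probability $e_I(z)P_D(x,b)(1+O(\sqrt{k/k'}))$. Apply this to both ends of the excursion.
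\end{proof}

The next lemma is the soft local time coupling \cite{PT}, in the form of \cite[Section 2]{CGPV}. Take a Poisson process with intensity $\bar\nu\otimes dt$, $t\ge0$, and list its points by increasing $t$. This gives i.i.d.\ cores $\gamma_1,\gamma_2,\dots$

\begin{lemma}\label{lem:slt}
Let $0<\varepsilon\le1/2$ and $s\ge1$. Suppose that each term of a sequence $\gamma'_1,\gamma'_2,\dots$ has, given the past, density in $[1-\varepsilon/10,1+\varepsilon/10]$ with respect to $\bar\nu$. The sequence can be sampled from the Poisson process so that, as multisets and for all $n$,
\[
\{\gamma_j:j\le(1-\varepsilon)n-\varepsilon s\}\subset\{\gamma'_j:j\le n\}\subset\{\gamma_j:j\le(1+\varepsilon)n+\varepsilon s\}.
\]
The inclusions hold on an event that is determined by the Poisson process and has probability at least $1-C\varepsilon^{-2}e^{-c\varepsilon^2s}$. Interleaved sequences attached to disjoint boxes can be sampled from independent Poisson processes.
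\end{lemma}

Indeed, the first $n$ selected points are those below a curve whose maximum and minimum have ratio at most $1+\varepsilon/4$. The event only asks that the heights of the points obey the law of large numbers.

Let $\Phi\ge0$ be an additive functional of a core. Suppose that its increments, and its mean from any starting point until the exit from $D$, are at most $\mathfrak g$. Then $\bar\nu(\Phi^k)\le k!(C\mathfrak g)^{k-1}\bar\nu(\Phi)$ by Khas'minskii's lemma. The maximal form of Bernstein's inequality gives
\begin{equation}\label{eq:lln}
P\Big[\exists n:\ \Big|\sum_{j\le n}\Phi(\gamma_j)-n\bar\nu(\Phi)\Big|>\varepsilon(n+s)\bar\nu(\Phi)\Big]\le2e^{-c\varepsilon^2s\bar\nu(\Phi)/\mathfrak g}.
\end{equation}

\subsection{Random interlacements}

Let $\V^v$ be the vacant set of random interlacements on $\Z^{d+1}$ \cite{Szn10}. As in \cite{LLW}, the level is normalized so that each site receives $v$ visits on average. We use the following theorem of Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST}. For fixed $0<v'<v<u_*<v''$, each of these events has probability at least $1-Ce^{-k^c}$:
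\begin{equation}\label{eq:sharp}
\begin{aligned}
&\text{$\V^v\cap B(0,k)$ has a cluster of diameter at least $k/5$;}\\
&\text{its clusters of diameter at least $k/10$ are connected in $\V^{v'}\cap B(0,2k)$;}\\
&\text{$0$ is not connected to distance $k$ in $\V^{v''}$.}
\end{aligned}
\end{equation}

\section{Reduction to one renormalization step}\label{sec:red}

Sections \ref{sec:red}--\ref{sec:step} take place in $\Z^2$. In this section we state the planar result for Poisson excursions and deduce it from Proposition \ref{prop:step}.

Put $M(\theta)=2^{\lceil\log^2\theta\rceil}$. Given a level $h$ and an integer $r_0$, let $\mathfrak B^+$ and $\mathfrak B^-$ be the $r_0$-neighbourhoods of $\{\ell>h\}$ and $\{\ell<h\}$. For $r\ge r_0$, let $\Cross^\pm(x,r)$ be the event that $\mathfrak B^\pm\cap B(x,2r)$ contains a $*$-path from $B(x,r)$ to distance $2r$ from $x$. It depends only on $\ell$ in $B(x,3r)$. It is increasing for the sign $+$ and decreasing for the sign $-$.

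\begin{theorem}\label{thm:poisson}
There are constants $h_0,C$ with the following property. Let $h\ge h_0$ and $M(2h)\le r_0\le\exp(h^{1/3})$. Let $R=2^nr_0$ and $U=h+\frac1\pi\log(R/r_0)$, and assume that $n\ge\log^4(2U)$. Then, with $D=B(0,M(2U)R)$,
\[
\PP^D_{U\mp CU^{0.99}}\big[\Cross^\pm(0,R)\big]\le\exp(-\log^4U).
\]
\end{theorem}

\begin{proposition}\label{prop:step}
Let $\theta$ exceed an absolute constant, and put $\fl=\log\theta$ and $M=M(\theta)$. Let $r\ge\max(r_0,M)$, $R=2^mr$ with $\fl^4\le m\le2\theta^{3/5}$, and $M\le M'\le M^2$. Set
\[
\gamma=\frac1\pi\log\frac Rr,\qquad u=\theta+\gamma\mp\theta^{0.59}.
\]
If $\PP_\theta^{B(0,Mr)}[\Cross^\pm(0,r)]\le e^{-\fl^4}$, then $\PP_u^{B(0,M'R)}[\Cross^\pm(0,R)]\le e^{-2\fl^4}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:poisson} assuming Proposition \ref{prop:step}]
Start at scale $r_0$ and level $\theta_0=h\mp h^{0.99}$. By \eqref{eq:tail} and (P2), the probability that some site of $B(0,3r_0)$ has $|\ell-\theta_0|\ge h^{0.99}$ is at most $Cr_0^2\exp(-ch^{0.6})$. So the hypothesis of the proposition holds.

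At level $\theta_j$, apply the proposition with $m=\lfloor\theta_j^{3/5}\rfloor$ and $M'=M(\theta_{j+1})$, where $\theta_{j+1}$ is the resulting value of $u$. Its conclusion implies the hypothesis for the next step. Once at most $2\theta_j^{3/5}$ dyadic scales remain, use all of them, with $M'=M(2U)$.

Before the last step, $\theta_{j+1}-\theta_j\ge c\theta_j^{3/5}$. Therefore $\sum_j\theta_j^{0.59}\le CU^{0.99}$, and the final level is $U+O(U^{0.99})$. Monotonicity in the level finishes the proof.
\end{proof}

\section{An almost harmonic observable}\label{sec:harm}

The main result of this section is Proposition \ref{prop:harm}. Here and in the next section we keep the notation of Proposition \ref{prop:step}, and work under $\PP=\PP^D_u$ with $D=B(0,M'R)$. We write $A\lesssim A'$, or $A=\tO(A')$, when $|A|\le C\fl^CA'$. Note that $u\sim\theta$ and that $M$ exceeds every fixed power of $u$.

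A \emph{scale} is a number $\rho=2^jr\le R/50$ with $j\ge0$. A \emph{box} of scale $\rho$ is a set $B=B(x,2\rho)$ with $x\in\rho\Z^2\cap B(0,2R)$. Its \emph{cell} is $B(x,\rho)$. Its \emph{envelopes} are the sets $B^+=B(x',M\rho)$ with $x'\in\rho\Z^2$ and $|x'-x|\le100\rho$.

Put $\Gamma_B(y)=G_D(y,y)-G_B(y,y)$. The function $G_D-G_B$ is harmonic in each variable on $B$. By (P2) and (P1), on the cell,
\begin{equation}\label{eq:Gamma}
\Gamma_B=\frac2\pi\log\frac{M'R}\rho+O(1)\le Cu^{3/5},\qquad|\nabla\Gamma_B|\le\frac C\rho,\qquad|\Delta\Gamma_B|\le\frac C{\rho^2}.
\end{equation}

\subsection{The observable}

Choose $b>\log3$ with $2b(1-3e^{-b})=1-e^{-b}$, and define
\[
f_0(L)=(1-e^{-bL/u})^3,\qquad f_1(L)=(f_0(L)-f_0(u))^2,\qquad\dev(L)=\min\{1,|L-u|/u\}.
\]
The function $f_0$ is increasing, $f_0'(u)\asymp1/u$, and $f_1\asymp\dev^2$. The choice of $b$ means that
\begin{equation}\label{eq:sqrt}
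f_0''(u)+\frac{f_0'(u)}{2u}=0,
\end{equation}
so $f_0$ has the shape of a square root near $u$. Both functions have the form $f(L)=\sum_{k=0}^6\mathsf a_ke^{-s_kL}$, where $s_k=kb/u$, the $\mathsf a_k$ are absolute constants, and
\begin{equation}\label{eq:mom}
\sum_k\mathsf a_ks_k=\sum_k\mathsf a_ks_k^2=0 .
\end{equation}
For such $f$, set
\[
s_k^B(y)=\frac{s_k}{1-s_k\Gamma_B(y)},\qquad\Psi^B_f(y)=\sum_k\mathsf a_k\prod_i\big(1-s_k^B(y)\lambda_i(y)\big).
\]
We use the same definition for any square $B\ni y$ with $\Gamma_B(y)\le Cu^{3/5}$. By Lemma \ref{lem:prod}, for two such squares with $B\cup\partial B\subset B'$,
\begin{equation}\label{eq:cons}
\EE\big[\Psi_f^B(y)\mid\F_{B'}\big]=\Psi_f^{B'}(y),\qquad\EE\Psi_f^B(y)=f(u).
\end{equation}
For $y$ in the cell of a box, write $L=L^B(y)$. Expanding the product gives, uniformly in $L\ge0$,
\begin{equation}\label{eq:expand}
\Psi^B_f(y)=f(L)-\Gamma_B(y)\,Lf''(L)+O(u^{-4/5}).
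\end{equation}

\subsection{Typical boxes}

Fix a box $B$, an envelope $B^+$ with centre $x'$, and $y$ in the cell. For functions of the four unit vectors $e$, write $\langle\phi,\phi'\rangle=\frac14\sum_e\phi(e)\phi'(e)$ and $|\phi|^2=\langle\phi,\phi\rangle$. For the $B$-excursion $i$, put $\lambda_i=\lambda_i(y)$ and
\[
v_i(e)=\frac{P_B(y+e,a_i)}{P_B(y,a_i)}-1,\qquad v'_i(e)=\frac{P_B(y+e,b_i)}{P_B(y,b_i)}-1 .
\]
These are $O(1/\rho)$ and have average $0$ over $e$. Moreover $\lambda_i(y+e)=\lambda_i(1+v_i(e))(1+v'_i(e))$. Set
\[
g_i=\lambda_i(v_i+v_i'),\qquad\alpha_i=\lambda_i(v_i'-v_i),\qquad q_i=\lambda_i\langle v_i,v_i'\rangle .
\]
Reversing the excursion changes the sign of $\alpha_i$ and preserves $\lambda_i$, $g_i$ and $q_i$.

We denote $B^+$-excursions by $\omega$, and write $i\in\omega$ when $i$ is part of $\omega$. Define $m_\omega=\sum_{i\in\omega}\lambda_i$, $L^+=L^{B^+}(x')$, and
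\[
g=\sum_ig_i,\qquad q=\sum_iq_i,\qquad S_1=\sum_i|g_i|^2,\qquad S_2=\sum_\omega\sum_{i\ne j\in\omega}\langle\alpha_i,\alpha_j\rangle .
\]
Under $\PP_1^{B^+}$, formula \eqref{eq:lambda} shows that $L$, $g$, $q$ have means $1,0,0$. Let $c_1,c_2$ be the means of $\rho^2S_1,\rho^2S_2$ under that law. They are deterministic, and $c_1,c_2\lesssim1$ by Lemma \ref{lem:prod}. Finally, call $\omega$ \emph{rigid} if its chronological loop erasure meets $B$.

\begin{definition}
The box $B$ is \emph{typical} for $B^+$ if at most $\fl^6$ excursions $\omega$ are rigid and, for every $y$ in the cell, $\max_\omega m_\omega\le\fl^8$ and
\[
|L-L^+|+\rho|g|+\rho^2|q|+|\rho^2S_1-c_1L^+|+|\rho^2S_2-c_2L^+|\le\fl^{30}\sqrt{u+L^+}.
\]
\end{definition}

\begin{lemma}\label{lem:typ}
On $\{L^+\le u^{3/2}\}$, the conditional probability given $\F_{B^+}$ that $B$ is not typical for $B^+$ is at most $e^{-2\fl^5}$.
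\end{lemma}

\begin{proof}
Given $\F_{B^+}$, the $\omega$ are independent bridges. Write $\lambda_\omega$ for their mean numbers of visits to $x'$, and fix $y$. Lemma \ref{lem:prod} with $s=-c/\fl^2$ gives $E[\exp(cm_\omega/\fl^2)-1]\le C\lambda_\omega$. So $\max m_\omega\le\fl^8/2$ outside an event of probability $e^{-c\fl^6}$.

Each of $L,\rho g,\rho^2q,\rho^2S_1,\rho^2S_2$ is a sum $\sum_\omega F(\omega)$. Here $F$ depends only on the core of $\omega$ in $B(x',200\rho)$, and $|F|\le C(m_\omega+m_\omega^2)$. By Lemma \ref{lem:core}, the conditional mean of the sum is $\nu(F)L^++o(1)$, and $\nu(F)$ equals $1,0,0,c_1,c_2$ respectively. After truncation at $m_\omega\le\fl^8$, the terms are $O(\fl^{16})$ and their total variance is $O(\fl^{24}L^+)$. Bernstein's inequality gives the required bound, with room to spare, outside probability $e^{-c\fl^6}$. By (P1), moving $y$ by $\rho u^{-5}$ changes $F$ by $O(u^{-5}(m_\omega+m_\omega^2))$. A union bound over a net therefore covers the whole cell.

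If $\omega$ is rigid, it makes no circuit around $B$ after its last visit to $B$. Such a circuit would hit the current loop erasure between $\partial B^+$ and $B$, and so erase all its points in $B$. Decompose $\omega$ at this last visit. The paths that leave $B$ and reach $\partial B(x,4\rho)$ without returning have total weight $O(1)$. By (P3) and (P1), $\omega$ is thus rigid with probability at most $C\lambda_\omega M^{-c}$. These probabilities sum to less than $1$, and independence gives the bound on the number of rigid excursions.
\end{proof}

\subsection{Two symmetries}

From now on $B^+$ is the concentric envelope of $B$. For $0\le t\le C/u$, let $\Pi(t)=\prod_k(1-t\lambda_k)$. Let $\Pi_i(t)$ and $\Pi_{ij}(t)$ be the same product with the indicated factors omitted. Put
\[
\mathsf A(t)=\sum_iq_i\Pi_i(t),\qquad\mathsf Q(t)=\sum_{i\ne j}\langle g_i,g_j\rangle\Pi_{ij}(t),\qquad\mathsf J(t)=\sum_{i\ne j}\langle\alpha_i,\alpha_j\rangle\Pi_{ij}(t).
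\]
Let $\mathsf J^\circ(t)$ be the part of $\mathsf J(t)$ in which $i$ and $j$ belong to the same $\omega$, or both belong to rigid excursions. We call $H$ a \emph{test function} if it is a bounded function of the values of $\ell$ outside $B\cup\partial B$.

\begin{lemma}\label{lem:sym}
For every test function $H$,
\[
-4\,\EE[H\mathsf A'(t)]=\EE[H(\mathsf Q(t)+\mathsf J(t))]=\EE[H(\mathsf Q(t)+\mathsf J^\circ(t))].
\]
\end{lemma}

\begin{proof}
After expanding, the first equality says that
\begin{equation}\label{eq:swap}
\EE\Big[H\sum_{i\ne j}\lambda_i\lambda_j\big(\langle v_i,v_i'\rangle+\langle v_j,v_j'\rangle\big)\Pi_{ij}\Big]=\EE\Big[H\sum_{i\ne j}\lambda_i\lambda_j\big(\langle v_i,v_j\rangle+\langle v'_i,v_j'\rangle\big)\Pi_{ij}\Big].
\end{equation}
Apply Mecke's formula to the one or two trajectories that contain $i$ and $j$, and sum over the interiors of these two excursions. By \eqref{eq:lambda}, their weights multiplied by $\lambda_i\lambda_j$ become
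\[
P_B(y,a_i)P_B(y,b_i)P_B(y,a_j)P_B(y,b_j),
\]
which is symmetric in the four points. The remaining pieces keep their product weights. Neither these weights, nor $H$, nor $\Pi_{ij}$ depends on the orientation of a piece.

If there are two trajectories, the pieces are four paths joining the four points to $\partial D$, and they are exchangeable. If there is one trajectory, we may assume that $i$ comes first, since both summands are symmetric in $i,j$. Then one piece runs from $b_i$ to $a_j$, and we may reverse it. In both cases the sum is invariant under exchanging $b_i$ and $a_j$. This exchanges the two sides of \eqref{eq:swap}.

For the second equality, decompose $\omega$ into its loop erasure and the loops attached to the successive vertices of that erasure. Reversing all the attached loops is an involution. It preserves the weight, the endpoints, the loop erasure and the local times of $\omega$. If $\omega$ is not rigid, each of its $B$-excursions lies inside one attached loop, and is simply reversed. So for $i\in\omega$ and $j\notin\omega$ the term $\langle\alpha_i,\alpha_j\rangle\Pi_{ij}$ changes sign, while $H$ and the set of rigid excursions are unchanged. Given $\F_{B^+}$, the involution preserves the law. All terms of $\mathsf J-\mathsf J^\circ$ therefore cancel.
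\end{proof}

\subsection{Almost harmonicity}

\begin{proposition}\label{prop:harm}
Let $B=B(x,2\rho)$ be a box, let $|y-x|\le\rho/2$, and let $f\in\{f_0,f_1\}$. There is a random variable $\mathcal R_f$ with $|\mathcal R_f|\le C(1+L)^3$ such that, for every test function $H$,
\[
\EE\big[H\,\Delta\Psi^B_f(y)\big]=\rho^{-2}\,\EE[H\mathcal R_f].
\]
On the event that $L^+\le u^{3/2}$ and $B$ is typical for $B^+$,
\begin{equation}\label{eq:R}
\mathcal R_{f_1}\lesssim u^{-1},\qquad\mathcal R_{f_0}\lesssim u^{-1}\big(\dev(L)+u^{-1/5}\big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the identity.} Fix $k\ge1$. Write $s=s_k^B(y)$ and $\eta(e)=s_k^B(y+e)/s-1$, and let $\bar\eta$ be the average of $\eta$. By \eqref{eq:Gamma}, $|\eta|\le C/(u\rho)$ and $|\bar\eta|\le C/(u\rho^2)$. On moving from $y$ to $y+e$, the $i$-th factor of the product decreases by
\[
s\lambda_i\big[(1+\eta)(1+v_i)(1+v_i')-1\big](e).
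\]
Expanding to second order and averaging over $e$, we find that the Laplacian of the product is
\[
-s\mathsf A(s)+\frac{s^2}2\mathsf Q(s)-s\bar\eta\sum_i\lambda_i\Pi_i(s)+\mathcal E,
\]
where
\[
\mathcal E=-s\sum_i\langle\eta,g_i\rangle\Pi_i(s)+s^2\sum_{i\ne j}\Big(\lambda_j\langle\eta,g_i\rangle+\tfrac12\lambda_i\lambda_j|\eta|^2\Big)\Pi_{ij}(s)+O\big((1+L)^3\rho^{-3}\big).
\]
Write $\mathsf A(s)=q+\int_0^s\mathsf A'(t)\,dt$ and apply Lemma \ref{lem:sym}. This gives the identity with
\begin{equation}\label{eq:Rdef}
\frac{\mathcal R_f}{\rho^2}=\sum_{k\ge1}\mathsf a_k\Big[\frac{s^2}2\mathsf Q(s)+\frac s4\int_0^s(\mathsf Q+\mathsf J^\circ)(t)\,dt-s\bar\eta\sum_i\lambda_i\Pi_i(s)+\mathcal E-sq\Big],
\end{equation}
where $s,\eta,\mathcal E$ depend on $k$. The bound $|\mathcal R_f|\le C(1+L)^3$ is immediate.

\emph{Step 2: estimates on the typical event.} Here $L\le Cu^{3/2}$ and $\rho^2|g|^2\lesssim u+L$. Also $\Pi(t)=e^{-tL}(1+O(L/u^2))$, and omitting a factor multiplies $\Pi(t)$ by $1+O(1/u)$. The pairs from distinct rigid excursions contribute $\tO(\rho^{-2})\Pi(t)$ to $\mathsf J^\circ(t)$. Hence
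\[
\rho^2\mathsf Q(t)=e^{-tL}\big(\rho^2|g|^2-c_1L+E_1\big),\qquad\rho^2\mathsf J^\circ(t)=e^{-tL}\big(c_2L+E_2\big),
\]
with $E_1,E_2\lesssim u+L$ always and $E_1,E_2\lesssim\sqrt u$ when $L\le2u$. In the same way $\rho^2\mathcal E\lesssim u^{-3/2}$.

By \eqref{eq:mom} and \eqref{eq:Gamma}, $\sum_k\mathsf a_ks_k^B(y)=O(\Gamma_B^2u^{-3})=O(u^{-9/5})$. The terms containing $q$ thus contribute $\tO(u^{-9/5}\sqrt{u+L})$ to $\mathcal R_f$. Altogether $\mathcal R_f\lesssim1/u$. This proves the first bound of \eqref{eq:R}, and the second one when $L\ge2u$.

For $L\le2u$ the same estimates give
\[
\mathcal R_f=\chi(L)\,\rho^2|g|^2+\beta(L)+\tO(u^{-13/10}).
\]
Here $\beta$ is a deterministic function with $\beta\lesssim u^{-1}$ and $\beta'\lesssim u^{-2}$, and
\[
\chi(L)=\sum_{k\ge1}\mathsf a_k\Big[\frac{s^2}2e^{-sL}+\frac s4\int_0^se^{-tL}dt\Big]=\frac12\Big(f''(L)+\frac{f'(L)}{2L}\Big)+O(u^{-12/5}).
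\]
For $f=f_0$, equation \eqref{eq:sqrt} gives $\chi(L)=O(u^{-2}(\dev(L)+u^{-2/5}))$. Hence, on the whole typical event,
\begin{equation}\label{eq:beta}
\mathcal R_{f_0}=\beta(u)+\tO\big(u^{-1}(\dev(L)+u^{-3/10})\big).
\end{equation}

\emph{Step 3: the constant is small.} Take $H=1$. By \eqref{eq:cons}, $\EE\Psi^B_{f_0}$ is constant, so $\EE\mathcal R_{f_0}=0$. By \eqref{eq:tail} and Lemma \ref{lem:typ}, the complement of the typical event contributes less than $u^{-2}$. Also $\EE\,\dev(L)\le Cu^{-1/5}$ by \eqref{eq:tail}. Taking expectations in \eqref{eq:beta} gives $\beta(u)\lesssim u^{-6/5}$, which completes the proof.
\end{proof}

\section{Unlikeliness of crossings}\label{sec:step}

In this section we prove Proposition \ref{prop:step}. We fix the sign and omit it from $\Cross$. Put $\Lambda=\exp(\fl^3)$, so that $r<R/\Lambda^3$.

\subsection{Exceptional sites are sparse}

Let $B^+=B(x',M\rho)$ be an envelope and $L^+=L^{B^+}(x')$. We call $x'$ \emph{exceptional at scale $\rho$} if $L^+\le u^{3/2}$ and one of the following holds:
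\begin{enumerate}
\item[(a)] some box with envelope $B^+$ is not typical for it;
\item[(b)] $\rho=r$, the event $\Cross(x',r)$ occurs, and $\pm(\theta-L^+)\ge u^{0.55}$.
\end{enumerate}

Given $\F_{B^+}$, case (a) has probability at most $e^{-\fl^5}$ by Lemma \ref{lem:typ}. For (b), consider the cores in $I=B(x',3r)$, for which $\capa\asymp\fl^{-2}$. By Lemma \ref{lem:core}, their number is a sum of independent indicators with mean $L^+\capa+o(1)$, and each core has density $1+O(M^{-1/2})$ with respect to $\bar\nu$. Apply Lemma \ref{lem:slt} with $\varepsilon=u^{-0.45}/100$ and $s=u\,\capa$. Outside probability $e^{-\fl^5}$, the cores are contained in those of $\PP_\theta^{B^+}$ for the sign $+$, and contain them for the sign $-$. By the hypothesis of Proposition \ref{prop:step},
\begin{equation}\label{eq:exc}
\PP[x'\text{ is exceptional at scale }\rho\mid\F_{B^+}]\le2e^{-\fl^4}.
\end{equation}

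Let $L_{\max}$ be the maximum of $L^B(y)$ and $L^+$ over all boxes, points of their cells, and envelopes. Let $\mathcal G$ be the event that:
\begin{enumerate}
\item[(G1)] $L_{\max}\le u^{3/2}$;
\item[(G2)] at scales $\rho\ge R/\Lambda^3$, no site is exceptional and every envelope has $|L^+-u|\le\fl^5\sqrt u$;
\item[(G3)] at each scale $\rho$, every square of a fixed tiling with side $\lceil\Lambda\rceil\rho$ contains at most $25uM^2$ exceptional sites.
\end{enumerate}

\begin{lemma}\label{lem:G}
We have $\PP[\mathcal G^c]\le e^{-\fl^5/2}$ and $\EE L_{\max}^6\le u^C$.
\end{lemma}

\begin{proof}
There are at most $\exp(Cu^{3/5})$ boxes and envelopes, and by (P1) it suffices to bound $L$ at their centres. So \eqref{eq:tail} gives (G1) and the moment bound. Only $O(\Lambda^6)$ envelopes occur in (G2), and for them $\Gamma\le C\fl^3$. Lemma \ref{lem:typ} and \eqref{eq:tail} then give (G2).

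A square that violates (G3) contains $\lfloor u\rfloor$ exceptional sites whose envelopes, together with their boundaries, are disjoint. Being exceptional is determined by the excursions in the envelope. Successive conditioning in \eqref{eq:exc} bounds the probability by $(C\Lambda^2e^{-\fl^4})^{\lfloor u\rfloor}\le e^{-u}$. A union bound concludes.
\end{proof}

\subsection{The explored set and an auxiliary walk}

Call $x\in r\Z^2$ \emph{open} if $\Cross(x,r)$ occurs. Let $\mathcal C$ be the union of the $*$-clusters of open sites in $r\Z^2\cap B(0,3R/2)$ that meet $B(0,R+r)$. Define the explored set
\[
K=B(0,R+5r)\cup\bigcup_{x\in\mathcal C}B(x,4r).
\]
It is connected. For each possible value $\mathsf C$, the event $\{\mathcal C=\mathsf C\}$ is determined by $\ell$ on the corresponding set $K$. Let $\mathcal A$ be the event that $\mathcal C$ reaches distance $3R/2$ from the origin. Then $\Cross(0,R)\subset\mathcal A$.

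On $\mathcal A$, choose a point $z$ outside $B(0,3R/2)$, as a function of $\mathcal C$, at distance between $R/(2\Lambda)$ and $R/\Lambda$ from $K$. Let $X$ be an independent simple random walk from $z$. Let $\tau$ be the first time at which it is within $8r$ of $K$, or at distance at least $R/10$ from $z$.

For a point $y$ that $X$ can visit up to time $\tau$, let $\rho(y)$ be the largest scale not exceeding $\mathrm{dist}(y,K)/8$. Let $B_y$ be a box of that scale whose centre is within $\rho(y)/2$ of $y$. Then $B_y\cup\partial B_y$ is disjoint from $K$. Define the clock
\[
\mathsf c_t=\sum_{j<t}\rho(X_j)^{-2}.
\]
Call $y$ \emph{spoiled} if it is within $100\rho(y)$ of a site that is exceptional at scale $\rho(y)$.

\begin{lemma}\label{lem:walk}
From any starting point, the mean of $\mathsf c_\tau$ is at most $Cu^{3/5}$. On $\mathcal G\cap\mathcal A$, the probability that $X$ visits a spoiled point by time $\tau$, or ends farther than $8r$ from $K$, is at most $\Lambda^{-c}$.
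\end{lemma}

\begin{proof}
From a point with $\rho(y)=\rho$, the walk hits the connected set $K$ within time $\rho^2$ with probability at least $c$. So it spends a mean time $O(\rho^2)$ at such points before $\tau$. There are $O(u^{3/5})$ scales, which proves the first claim. By (P3), the walk reaches distance $R/10$ from $z$ before hitting $K$ with probability at most $C\Lambda^{-c}$.

By (G2), spoiled points occur only at scales $\rho<R/\Lambda^3$. Fix such a scale, and consider the squares of (G3) that come within $200\rho$ of $K$. Let $3S$ be the concentric triple of such a square $S$. The walk starts outside every $3S$. Once in some $3S$, it hits $K$ before moving a distance $C\Lambda\rho$ with probability at least $c$. Hence the mean number of triples that it enters before hitting $K$ is at most $C$.

Let $x'\in S$ be an exceptional site within $200\rho$ of $K$. After entering $3S$, the walk comes within $100\rho$ of $x'$ before hitting $K$ with probability at most $C\Lambda^{-c}$, by (P3). So scale $\rho$ contributes at most $CuM^2\Lambda^{-c}$. Sum over the scales and decrease $c$.
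\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

Suppose that $\PP[\mathcal A]>e^{-2\fl^4}$. Let $\tE$ be the joint expectation of the trajectories and of $X$, conditioned on $\mathcal A$. Write $\Psi_f(y)$, $L(y)$ and $\mathcal R_f(y)$ for the quantities attached to the box $B_y$.

For a value $\mathsf C$ compatible with $\mathcal A$, put
\[
F(y)=\EE[\Psi_f(y);\,\mathcal C=\mathsf C].
\]
If $y'$ is a neighbour of $y$, we may compute $F(y')$ with $B_y$ in place of $B_{y'}$. To see this, apply \eqref{eq:cons} to a square around $y'$ of radius $\rho(y)/8$, which lies in both boxes. The indicator of $\{\mathcal C=\mathsf C\}$ is a test function for $B_y$. So Proposition \ref{prop:harm} gives
\[
\Delta F(y)=\rho(y)^{-2}\,\EE[\mathcal R_f(y);\,\mathcal C=\mathsf C].
\]
Apply optional stopping to $F(X_t)$ and sum over $\mathsf C$. For every stopping time $\sigma\le\tau$ of $X$, which may also depend on $\mathcal C$,
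\begin{equation}\label{eq:dynkin}
\tE\Psi_f(X_\sigma)-\tE\Psi_f(z)=\tE\sum_{t<\sigma}\rho(X_t)^{-2}\mathcal R_f(X_t).
\end{equation}
By Lemma \ref{lem:G} and the Cauchy--Schwarz inequality, $\mathcal G^c$ contributes $O(u^{-2})$ to the right side. So do the spoiled points on $\mathcal G$, by Lemma \ref{lem:walk} and (G1). At all other points \eqref{eq:R} applies. Moreover, (G2) and \eqref{eq:expand} give
\begin{equation}\label{eq:start}
\tE\Psi_{f_0}(z)=f_0(u)+\tO(u^{-1/2}),\qquad\tE\Psi_{f_1}(z)\lesssim u^{-4/5}.
\end{equation}

\emph{Step 1: $L$ stays close to $u$.} For $f=f_1$, the right side of \eqref{eq:dynkin} is $\tO(u^{3/5}u^{-1})$. By \eqref{eq:expand}, $\Psi_{f_1}=f_1(L)+O(u^{-2/5})$. Since $f_1\asymp\dev^2$, we obtain
\begin{equation}\label{eq:dev}
\tE\,\dev(L(X_\sigma))\lesssim u^{-1/5}\qquad\text{for every such }\sigma .
\end{equation}
For $a\ge0$, let $\sigma_a$ be the time $t$ with $\mathsf c_t\le a<\mathsf c_{t+1}$, or $\tau$ if that comes first. This is a stopping time, and
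\[
\tE\sum_{t<\tau}\rho(X_t)^{-2}\dev(L(X_t))=\int_0^\infty\tE\big[\dev(L(X_{\sigma_a}));\,a<\mathsf c_\tau\big]\,da\lesssim u^{3/5}u^{-1/5}.
\]
Here we used \eqref{eq:dev} for $a\le\fl^2u^{3/5}$. Larger $a$ are negligible, because Lemma \ref{lem:walk} and the Markov property give $\mathsf c_\tau$ an exponential tail on the scale $u^{3/5}$.

\emph{Step 2: the mean of $\Psi_{f_0}$ is conserved.} Insert the last bound and \eqref{eq:R} into \eqref{eq:dynkin}, with $f=f_0$ and $\sigma=\tau$. The right side is $\tO(u^{-3/5})$. With \eqref{eq:start}, this gives
\begin{equation}\label{eq:conserved}
\tE\Psi_{f_0}(X_\tau)=f_0(u)+\tO(u^{-1/2}).
\end{equation}

\emph{Step 3: the boundary values contradict this.} Outside an event of conditional probability $O(u^{-2})$, the event $\mathcal G$ occurs and $X_\tau$ is an unspoiled point at distance $8r$ from $K$. It is then within $12r$ of an open site $x'\in\mathcal C$, and $x'$ is not exceptional at scale $r$. As (a) and (b) both fail at $x'$,
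\[
\pm\big(L(X_\tau)-\theta\big)\ge-2u^{0.55}.
\]
At this point $\Gamma_B=2\gamma+O(\fl^2)$ by \eqref{eq:Gamma}. By \eqref{eq:sqrt}, $-Lf_0''(L)=\frac12f_0'(u)+O(\dev(L)/u)$. Now use \eqref{eq:expand}, \eqref{eq:dev}, the monotonicity of $f_0$, and $|\theta-u|\le Cu^{3/5}$. They give
\[
\pm\big(\tE\Psi_{f_0}(X_\tau)-f_0(u)\big)\ge f_0'(u)\big(\pm(\theta+\gamma-u)-2u^{0.55}\big)-\tO(u^{-3/5})\ge cu^{-0.41}.
\]
For large $\theta$ this contradicts \eqref{eq:conserved}. Hence $\PP[\mathcal A]\le e^{-2\fl^4}$. \qed

\section{From Poisson excursions to random walk}\label{sec:walk}

In this section we transfer Theorem \ref{thm:poisson} to planar walks. We then relate the planar local time to the vacant set of the thin cylinder.

\subsection{Planar walks}

Let $Y$ be simple random walk on the torus $(\Z/N\Z)^2$ or on the cylinder $(\Z/N\Z)\times\Z$. Let $\ell_t$ count its visits before time $t$. Let $\bar\ell_t(x)$ be the average of $\ell_t$ over the torus in the first case, and over the circle through $x$ in the second.

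Take $h,r_0$ as in Theorem \ref{thm:poisson}, possibly depending on $N$. Put $U=h+\frac1\pi\log N$ and assume that $\log^4U+\log r_0=o(\log N)$. Let $M=M(2U)$, and choose $R=2^nr_0$ in $(N/(2M^2),N/M^2]$.

\begin{proposition}\label{prop:planar}
Fix $\varepsilon\in(0,1)$, and let $x$ be at distance more than $2N/M$ from $Y_0$. For large $N$, outside an event of probability $\exp(-\frac12\log^4U)$, the following holds for all $t$. If $\bar\ell_t(x)\le(1-\varepsilon)U$, then $\Cross^+(x,R)$ fails for $\ell_t$. If $\bar\ell_t(x)\ge(1+\varepsilon)U$, then $\Cross^-(x,R)$ fails for $\ell_t$.
\end{proposition}

\begin{proof}
Let $I=B(x,3R)$, and let $D$ be the domain of Theorem \ref{thm:poisson}, centred at $x$. Let $\varrho$ be $e_I/\capa$ minus the uniform probability measure that defines $\bar\ell_t(x)$. This is a difference of two probability measures, supported in a band of height at most $N$, whose logarithmic potentials at scale $N$ are $O(\log M)$. Hence $-\Delta\psi=\varrho$ has a solution with $\|\psi\|_\infty\le C\log M$.

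Let $\phi=1\pm\kappa\psi$ with $0<\kappa\le c/\log M$. The process
\[
\phi(Y_t)\prod_{j<t}\frac{\phi(Y_j)}{\phi(Y_j)+\Delta\phi(Y_j)}
\]
is a positive martingale. It is at least $c\exp(\pm\kappa\langle\ell_t,\varrho\rangle-C\kappa^2\log M\,\langle\ell_t,|\varrho|\rangle)$, where the brackets denote sums over sites. Take $\kappa=c\varepsilon/\log M$ with $c$ small, and use the maximal inequality. Outside probability $e^{-\sqrt U}$, for all $t$,
\[
\big|\langle\ell_t,e_I\rangle/\capa-\bar\ell_t(x)\big|\le\tfrac{\varepsilon}{100}\big(\bar\ell_t(x)+U\big).
\]

Apply Lemmas \ref{lem:core} and \ref{lem:slt} to the successive cores of $Y$ in $I$, with $s=U\capa$ and accuracy $\varepsilon/100$. Apply \eqref{eq:lln} to the $e_I$-weighted number of visits. Outside probability $Ce^{-\sqrt U}$, we get the following for all $t$. When $\bar\ell_t(x)\le(1-\varepsilon)U$, the cores begun before time $t$ are contained in those of $\PP^D_{(1-\varepsilon/2)U}$. When $\bar\ell_t(x)\ge(1+\varepsilon)U$, the completed cores contain those of $\PP^D_{(1+\varepsilon/2)U}$. Since $\log(R/r_0)\sim\log N$, Theorem \ref{thm:poisson} applies.
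\end{proof}

\subsection{Regular columns}

Consider the walk of Theorem \ref{thm:cyl}, and let $\V(t)$ be the complement of its range at time $t$. Project the walk to $(\Z/N\Z)\times\Z$ and delete consecutive repetitions. This gives a planar simple random walk $Y$. We now index its visit counts $\ell_t$ by the time of the original walk.

A step of the original walk moves $Y$ with probability $2/(d+1)$. The natural clock of the column above a planar site $x$ is therefore
\[
\mathsf s_x(t)=\frac{d+1}{2w^{d-1}}\,\ell_t(x).
\]
Fix $\delta\in(0,u_*/4)$ with $\delta<1/4$, and put $k=\lfloor\sqrt w\rfloor$. Call a connected set \emph{large} if its diameter is at least $k/10$.

\begin{definition}
A planar site $x$ is \emph{regular} if, for every vertex $y$ above $x$ and all times $t,t'$:
\begin{enumerate}
\item[(R1)] if $\mathsf s_{x'}(t)\le u_*-\delta$ for some $x'\in B(x,1)$, then $\V(t)\cap B(y,k-1)$ contains a large set;
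\item[(R2)] if $\mathsf s_x(t)\le u_*-3\delta$ and $\mathsf s_x(t')\ge u_*-2\delta$, then any two large subsets of $\V(t')\cap B(y,k)$ are connected in $\V(t)$;
\item[(R3)] if $\mathsf s_x(t)\ge u_*+\delta$, then $y$ is not connected to distance $k$ in $\V(t)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:reg}
With probability tending to $1$, no $*$-path of irregular sites at heights in $[-N^2,N^2]$ has diameter at least $w\log^2N$.
\end{lemma}

\begin{proof}
Fix $\varepsilon$ small in terms of $\delta$, and then a constant $M_0$ large in terms of $\varepsilon$. Consider a site $x$ at distance more than $M_0w$ from $Y_0$. For $y$ above $x$, let $n_y(t)$ be the number of cores begun by time $t$ for the pair $B(y,2k)\subset B(y,w/4)$. Let $\capa_y\asymp k^{d-1}$ be the capacity of this pair.

\emph{The clocks agree.} Use the cores for the pair formed by the columns above $B(x,w)$ and above $B(x,M_0w)$. Consider two additive functionals of such a core. The first is the number of planar visits to a given $x'\in B(x,1)$. Its $\nu$-integral is $2w^{d-1}/(d+1)$, and $\mathfrak g\le C\log w$. The second is the number of cores at $y$. Its $\nu$-integral is $\capa_y$, and $\mathfrak g\le C$. Lemmas \ref{lem:core} and \ref{lem:slt} and \eqref{eq:lln}, with $s$ the capacity of the pair of columns, give
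\begin{equation}\label{eq:clocks}
|n_y(t)/\capa_y-\mathsf s_{x'}(t)|\le C\varepsilon(1+\mathsf s_{x'}(t))\qquad\text{for all }t,\ x',\ y,
\end{equation}
outside an event of probability $e^{-w^c}$.

\emph{Comparison with interlacements.} The box $B(y,w/4)$ embeds in $\Z^{d+1}$. Lemma \ref{lem:core} applies both to the cores of our walk at $y$ and to those of random interlacements, listed by label. Sample both from one Poisson process by Lemma \ref{lem:slt}, with $s=\capa_y$. The number of interlacement cores up to a fixed level $v$ is a compound Poisson variable with mean $v\,\capa_y$ and geometric tails for its jumps. It is thus within $\varepsilon\capa_y$ of its mean outside probability $e^{-w^c}$.

Now apply \eqref{eq:sharp}. Use level $u_*-\delta/2$ for the first event, the levels $u_*-7\delta/3>u_*-8\delta/3$ for the second, and level $u_*+\delta/2$ for the third. Outside probability $e^{-w^c}$, (R1)--(R3) hold at $y$ with the clock $n_y/\capa_y$ in place of $\mathsf s$, and with a margin $\delta/10$ in each threshold. Together with \eqref{eq:clocks}, this gives (R1)--(R3) at $y$.

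\emph{Peierls argument.} Take $j$ sites at mutual distance more than $3M_0w$. For each of the two kinds of failure above, the couplings at these sites use independent Poisson processes. If all $j$ sites are irregular, then at least half of them fail in the same way. After a union bound over that half and over the vertices $y$, the probability is at most $e^{-jw^c}$, for a smaller $c$.

A path as in the statement passes through a $*$-connected chain of order $\log^2N$ blocks of side $4M_0w$. From it we extract $j=\lceil\log N\rceil$ separated sites far from $Y_0$. There are at most $CN^3(Cw)^{Cj}$ choices, and $CN^3(Cw)^{Cj}e^{-jw^c}\to0$.
\end{proof}

\section{Denouement}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Take $h=h_0$ for (i) and $h=b\log N$ for (ii) and (iii), with $r_0=M(2h)$. Here $\bar\ell_t\sim a\log N$. For some $\varepsilon>0$, this is at most $(1-\varepsilon)U$ in cases (i) and (ii), and at least $(1+\varepsilon)U$ in case (iii).

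Apply Proposition \ref{prop:planar} at the points of a grid of mesh at most $R$ that are farther than $2N/M$ from $Y_0$. There are $O(M^4)$ such points, so the total error tends to $0$. A $*$-connected subset of $\mathfrak B^\pm$ with diameter at least $10N/M$ would cross the annulus around one of them. This proves (i)--(iii). The statements about $\mathsf H_N$ follow by planar duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cyl}]
Fix a small $\delta>0$ and set
\[
h_-=\frac{2w^{d-1}}{d+1}(u_*-3\delta),\qquad h_+=\frac{2w^{d-1}}{d+1}(u_*+\delta),\qquad r_0=\lceil2w\log^2N\rceil M(w^d).
\]
The assumptions on $w$ allow us to use Proposition \ref{prop:planar} with $h=h_\pm$. Put $U_\pm=h_\pm+\frac1\pi\log N$ and $U=\frac{2w^{d-1}}{d+1}u_N$. By \eqref{eq:uN}, $|U_\pm/U-1|\le3\delta/u_*$. Let $\sigma_\pm$ be the first time at which $\max_x\bar\ell_t(x)\ge(1\pm2\delta)U_\pm$.

The height of the walk moves with probability $1/(d+1)$ at each step. We use the invariance principle for local times \cite{CR}, together with the law of large numbers for holding times. Rescale height by $u_N|\mathbb T_N|/(d+1)$ and time by $u_N^2|\mathbb T_N|^2/(d+1)$. Then $\bar\ell/U$ converges to Brownian local time, uniformly in space and on bounded time intervals. This has three consequences. First, by Brownian scaling,
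\begin{equation}\label{eq:sigma}
\frac{(d+1)\,\sigma_\pm}{u_N^2|\mathbb T_N|^2}\Big(\frac{U}{(1\pm2\delta)U_\pm}\Big)^2\Longrightarrow\zeta .
\end{equation}
Second, with probability tending to $1$, the walk stays at heights below $U^2N/2$ in absolute value until time $\sigma_+$. Third, with probability tending to $1$, $\bar\ell_{\sigma_+}\ge(1+\delta)U_+$ on a band of height $4N$.

Apply Proposition \ref{prop:planar} with $\varepsilon=\delta$, for both values of $h$, on grids of mesh at most $R$ covering the heights in $[-2U^2N,2U^2N]$. These have $O(U^2M^4)$ points, so the total error tends to $0$. We also work on the event of Lemma \ref{lem:reg}.

\emph{Upper bound.} At time $\sigma_+$, the set $\mathfrak B^-$ for $h=h_+$ has no $*$-crossing of the band. So the band contains a non-contractible cycle that avoids $\mathfrak B^-$. Every site within $r_0$ of this cycle has $\mathsf s_x(\sigma_+)\ge u_*+\delta$.

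Suppose that a path in $\V(\sigma_+)$ joined the two ends of the cylinder. Its projection would meet the cycle. By Lemma \ref{lem:reg}, it would pass through a regular site within $r_0$ of the cycle, contradicting (R3). Hence $T_N\le\sigma_+$.

\emph{Lower bound.} Let $t=\sigma_-$. The set $\mathfrak B^+$ for $h=h_-$ has only $*$-components of diameter $o(N)$. So some planar path from height $-U^2N$ to height $U^2N$ avoids it. Within $r_0$ of this path, $\mathsf s_x(t)\le u_*-3\delta$.

Consider the sites that are irregular or have $\mathsf s_x(t)>u_*-3\delta$. A non-contractible $*$-cycle of such sites between these heights would meet the path. It would then contain a $*$-path of irregular sites of diameter at least $r_0-1$, which Lemma \ref{lem:reg} excludes. By duality, there is a planar path $x_0,\dots,x_n$ between the same heights, all of whose sites are regular and satisfy $\mathsf s_{x_j}(t)\le u_*-3\delta$.

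Let $y_j$ be the vertex above $x_j$ with fibre coordinate $0$. Let $t_j>t$ be the first time at which $\mathsf s_{x_j}\ge u_*-2\delta$; it is finite by recurrence. By (R1) and (R2), large subsets of $\V(t_j)\cap B(y_j,k)$ exist and all lie in one component $\mathcal K_j$ of $\V(t)$. By (R1) at time $\max(t_j,t_{j+1})$, there is a large set contained both in $\V(t_j)\cap B(y_j,k)$ and in $\V(t_{j+1})\cap B(y_{j+1},k)$. Thus $\mathcal K_j=\mathcal K_{j+1}$ for all $j$. The first and last boxes lie beyond the range of the walk at time $t$, so this component contains both ends. Hence $T_N>\sigma_-$.

We have shown that $\sigma_-<T_N\le\sigma_+$ with probability tending to $1$. Use \eqref{eq:sigma} and let $\delta\to0$.
\end{proof}

\begin{remark}
We close with the limits of these results.

\textbf{1)} Theorem \ref{thm:cyl} is not proved for widths below $(\log\log N)^4$, and in particular not for bounded widths. The lower bound on $w$ makes the corridors of width $r_0$ wider than every cluster of irregular sites. We have also not treated $w>\exp((\log N)^{1/5})$, where the shift in \eqref{eq:uN} is negligible. The case $w=N$ is the theorem of \cite{LLW}.

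\textbf{2)} The constant $h_0$ in Theorem \ref{thm:torus} cannot be $0$, since the range is connected. We do not know its best value, nor the size of $\mathsf H_N$ at $a=1/\pi$.

\textbf{3)} The error $U^{0.99}$ in Theorem \ref{thm:poisson} is not optimal. For $a>1/\pi$ we expect $\mathsf H_N$ to fluctuate on the scale $\sqrt{\log N}$.
\end{remark}

\end{document}
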